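\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[capitalize]{cleveref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}

\title{Homeomorphisms of the Birman--Series set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the Birman--Series set of a closed hyperbolic surface, that is, the union of all its geodesic laminations, as an abstract topological space. We prove that this space determines the hyperbolic metric. More precisely, a homeomorphism between the Birman--Series sets of two surfaces agrees with an isometry on all simple closed geodesics. The homeomorphism group of the closure of the union of these geodesics is the finite isometry group of the surface. The rigidity is local: any non-empty open subset of this closure already determines the surface up to isometry.
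\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a closed connected orientable hyperbolic surface of genus $g\geq2$. Many spaces built from $X$ have no automorphisms besides those coming from homeomorphisms of the surface. This is known for several kinds of structure:
\begin{enumerate}
\item complex and metric structures on Teichm\"uller space \cite{Ro,Wa};
\item simplicial structures, beginning with the curve complex \cite{Iv};
\item topologies on spaces of laminations: the quotient topology on unmeasured laminations \cite{Pa,Oh}, Thurston's topology on geodesic laminations \cite{CPP}, and the left Hausdorff topology of Ohshika and Papadopoulos \cite{OP}.
\end{enumerate}

The theorems in the last group have two limitations. The topologies do not separate points, and rigidity fails for the ordinary Hausdorff metric topology \cite{CPP}. Moreover, none of these spaces depends on the hyperbolic metric, so that the most they can recover is the topological surface. Even the H\"older class of the Hausdorff metric is independent of the hyperbolic structure \cite{ZB}.

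In this paper we replace the set of geodesic laminations by their union. This is a compact metrisable space, and we show that its topology alone recovers the hyperbolic metric.

Birman and Series \cite{BS} proved that this union is nowhere dense and has Hausdorff dimension one. Their theorem underlies McShane's identity \cite{Mc}. It has been extended by Lenzhen and Souto \cite{LS}, and made quantitative by Buser and Parlier \cite{BP1,BP2}. These works concern the size and the position of the set. We know of no earlier result on its homeomorphism type.

The closest rigidity results make stronger assumptions on the map. Yang \cite{Ya} showed that a bijection between compact hyperbolic surfaces with boundary is an isometry if it and its inverse send every geodesic to a geodesic. Bonk, Kleiner and Merenkov \cite{BKM} and Merenkov \cite{Me} proved global and local rigidity theorems for quasisymmetric maps of round carpets. Kapovich and Kleiner \cite{KK} constructed hyperbolic groups whose boundaries are topologically rigid. Our maps are merely continuous, and they are not assumed to preserve geodesics or to extend to the surface. We borrow from quasisymmetric rigidity the idea of studying a map by blowing it up, although here the blow-up is in one direction only.

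We now name the two spaces to be considered.

\begin{definition}
The \emph{Birman--Series set} $B(X)$ is the union of all complete geodesics on $X$ without transverse self-intersection. We denote by $C(X)\subset B(X)$ the closure of the union of all simple closed geodesics.
\end{definition}

Throughout, $Y$ is a second closed connected orientable hyperbolic surface, of any genus. Isometries may reverse orientation. Our main results are the following.

\begin{theorem}\label{main}
Every homeomorphism $C(X)\to C(Y)$ is the restriction of a unique isometry $X\to Y$. Every homeomorphism $B(X)\to B(Y)$ agrees on $C(X)$ with a unique isometry $X\to Y$.
\end{theorem}

\begin{theorem}\label{local}
Let $Z$ stand for either $B$ or $C$. Let $U\subset Z(X)$ and $V\subset Z(Y)$ be open subsets, each meeting a simple closed geodesic, and let $h:U\to V$ be a homeomorphism. Then $X$ and $Y$ are isometric, and for every $x\in U\cap C(X)$ there is an isometry $f:X\to Y$ with $f(x)=h(x)$. If no non-trivial isometry of $X$ fixes $x$, then $h=f$ on a neighbourhood of $x$ in $C(X)$.
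\end{theorem}

Every non-empty open subset of $C(X)$ meets a simple closed geodesic. The two theorems therefore give the following.

\begin{corollary}
\begin{enumerate}[(a)]
\item The spaces $B(X)$ and $B(Y)$ are homeomorphic if and only if $X$ and $Y$ are isometric.
\item The natural homomorphism $\mathrm{Isom}(X)\to\mathrm{Homeo}(C(X))$ is an isomorphism.
\item The germs of $C(X)$ at $x$ and of $C(Y)$ at $y$ are homeomorphic if and only if some isometry $X\to Y$ takes $x$ to $y$.
\end{enumerate}
\end{corollary}

\begin{remark}
The set $B(X)$ contains isolated geodesics, such as the incoherent leaves of \cite{OP}. An arc of such a geodesic which meets no other simple geodesic can be reparametrised at will. This is why the conclusions concern $C(X)$.
\end{remark}

The main difficulty is to follow a geodesic through the infinitely many others that cross it. We first blow up $h$ along a leaf spiralling between two closed geodesics of incommensurable lengths. On each uncrossed segment of this leaf, $h$ turns out to preserve length (\S\S\ref{s:lines}--\ref{s:gaps}). The same blow-up confines the image of a closed geodesic to a finite graph, and we deduce that this image is a geodesic (\S\ref{s:closed}). Finally we recover the Fuchsian group from an open set of simple geodesics (\S\ref{s:iso}). Ivanov's theorem is not used.

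\section{Preliminaries}
We refer to \cite{CEG,CB} for the standard facts on geodesic laminations used below. We write $\widetilde X$ for the universal cover, $\Gamma_X$ for the deck group, and $|d|$ for the length of a closed geodesic $d$. A \emph{model} for $X$ is an isometry, of either orientation, between $\widetilde X$ and the upper half-plane. Models form a compact space modulo $\Gamma_X$. The geodesic with endpoints $p,q$ is denoted by $(p,q)$.

Two geodesics \emph{cross on $X$} if their projections meet transversely. This is an open condition. A geodesic is \emph{simple} if it does not cross itself on $X$. The closure of the projection of a simple geodesic is a lamination, so a simple geodesic crosses no geodesic in this closure. Let $\Sigma(X)$ be the set of simple geodesics of $\widetilde X$, and $\Sigma_0(X)$ the closure of the set of lifts of simple closed geodesics. Their unions project onto $B(X)$ and $C(X)$.

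In a minimal lamination other than a closed geodesic, all but finitely many leaves are \emph{regular}: a lift is approached from both sides by lifts of leaves sharing no endpoint with it. The lifts of regular leaves form a dense subset of $\Sigma_0(X)$. So do the lifts of non-separating simple closed geodesics.

\begin{lemma}\label{regular}
A lift of a regular leaf shares no endpoint with another simple geodesic.
\end{lemma}
\begin{proof}
Another geodesic $\tau$ with a common endpoint crosses the leaves which approach the given one on the side of $\tau$. Half-leaves of a minimal lamination are dense in it, so these leaves lie in the closure of the projection of $\tau$. Hence $\tau$ is not simple.
\end{proof}

\begin{lemma}\label{sign}
Let $\tilde d$ be a lift of a simple closed geodesic $d$, and let $\sigma\neq\tilde d$ share an endpoint with $\tilde d$. Every simple geodesic close enough to $\sigma$ either has this same endpoint or crosses $\tilde d$.
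\end{lemma}
\begin{proof}
Take a model with $\tilde d=(0,\infty)$ and $\sigma=(1,\infty)$. If $0<e^{|d|}p<q<\infty$, then $(p,q)$ crosses its translate $(e^{|d|}p,e^{|d|}q)$.
\end{proof}

We use the theorem of Birman and Series in the form given by their proof \cite{BS}.

\begin{theorem}\label{BS}
For every compact subset of $\widetilde X$ there are $C,k,\rho>0$ such that, for all $n\geq1$, the simple geodesics meeting it can be covered by $Cn^k$ sets of diameter at most $Ce^{-\rho n}$.
\end{theorem}

Call a bounded subset of a Euclidean space \emph{thin} if its upper box dimension is zero. Finite products and Lipschitz images of thin sets are thin. By \cref{BS}, the set $E(X)$ of endpoints of simple geodesics is a countable union of thin sets. Consequently,
\begin{equation}\label{null}
\text{the values of a rational function at tuples from $E(X)$ form a null set.}
\end{equation}

\begin{lemma}\label{progression}
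For each $\rho\in(0,1)$ there is a finite set $\mathcal D(\rho)$ of simple closed geodesics on $Y$, whose lengths are rational multiples of $\log\rho$, with the following property. If in some model for $Y$ all the geodesics $(\rho^m,\infty)$, $m\in\mathbb Z$, are simple, then the closure of the projection of $(0,\infty)$ contains a member of $\mathcal D(\rho)$.
\end{lemma}
\begin{proof}
The hypothesis on the model is closed, and invariant under $z\mapsto\rho z$. It implies that $(0,\infty)$ is simple. Choose a minimal lamination in the closure of its projection. Each leaf of this lamination is the projection of $(0,\infty)$ in another model satisfying the hypothesis. By \cref{regular}, no leaf is regular, so the lamination is a closed geodesic $d$.

Suppose then that $(0,\infty)$ covers $d$. The set of $t>0$ for which $(t,\infty)$ is simple is closed in $\mathbb R_{>0}$ and has empty interior. It contains $\rho^{\mathbb Z}$ and is invariant under multiplication by $e^{|d|}$. Hence $|d|/\log\rho$ is rational.

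The geodesics $(\rho^m,\infty)$ spiral onto $d$, so they do not cross it. Every other lift of $d$ on the right of $(0,\infty)$ thus has both endpoints in one interval $[\rho^{m+1},\rho^m]$. Its distance from $(0,\infty)$ is at least some $w=w(\rho)>0$. Therefore $d$ has an embedded half-collar of width $w/2$, and $|d|\sinh(w/2)\leq\mathrm{area}(Y)$. This leaves finitely many possibilities for $d$.
\end{proof}

We also need curves of incommensurable lengths. We use the following theorem of Liardet \cite{Li}; see also \cite{La}. \emph{If an algebraic curve in $(\mathbb C^*)^2$ contains infinitely many points of a subgroup of finite rank, then infinitely many of these points satisfy one equation $x^py^q=\mathrm{const}$, with $(p,q)\in\mathbb Z^2\setminus\{0\}$.}

\begin{lemma}\label{incomm}
Let $d$ and $e$ be crossing simple closed geodesics, and let $e_n$ be obtained from $e$ by $n$ Dehn twists along $d$. Given $L>0$, the ratio $|e_n|/L$ is irrational for all but finitely many $n$.
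\end{lemma}
\begin{proof}
After a Fenchel--Nielsen twist of length $t$ along $d$, the quantity $2\cosh(|e|/2)$ equals $F(e^{t/2})$ for a non-constant real Laurent polynomial $F$. We have $F>2$ on $\mathbb R_{>0}$. With a suitable sign convention, the points $(x,y)=(e^{|e_n|/2},e^{n|d|/2})$ lie on the curve $x+1/x=F(y)$. Those with $|e_n|/L$ rational lie in a group of finite rank.

If there are infinitely many of them, then infinitely many satisfy $x=Cy^r$, with $C>0$ and $r\in\mathbb Q$. Hence $F(y)=Cy^r+C^{-1}y^{-r}$ identically. Then $F$ is constant or takes the value $2$ on $\mathbb R_{>0}$, a contradiction.
\end{proof}

Finally, we recall how Dehn twists act at infinity. Let $D$ be a multicurve, and $R$ a component of the complement of its preimage. Twist $N(d)$ times along each component $d$, in a fixed direction, and take the lift fixing $R$ outside collars. Its boundary map preserves $\Sigma_0(X)$. Suppose that $\xi\in\partial\widetilde X$ is separated from $R$ by infinitely many lifts $e_0,e_1,\dots$ of components of $D$, in this order. Let $N_i$ be the exponent attached to $e_i$. Let $\gamma_i$ generate the stabiliser of $e_i$ and translate in the direction of twisting, with attracting and repelling points $\gamma_i^\pm$. The image of $\xi$ is
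\begin{equation}\label{twist}
\xi(N)=\gamma_0^{N_0}\cdots\gamma_i^{N_i}\,\zeta_i(N),
\end{equation}
where $\zeta_i(N)$ lies in the closed arc cut off by $e_{i+1}$. It follows that $\zeta_i(N)\to\gamma_{i+1}^+$ when all exponents tend to $+\infty$.

\section{Thin families of lines}\label{s:lines}
In a model we use the coordinates $x=|z|^2$, $y=\operatorname{Re}z$. The geodesic $(p,1/r)$ becomes the straight line
\[
y=\frac{p+rx}{1+pr}.
\]
The geodesic $(0,\infty)$ is the $x$-axis, with arc length $\frac12\log x$. We identify a line $y=a+bx$ both with this affine function and with the point $(a,b)$.

We fix a non-principal ultrafilter. Limits of rescaled objects are taken along it, and ``for large $k$'' means for all $k$ in one of its members. The limit of a sequence of sets consists of the limits of sequences of their points.

\begin{lemma}\label{tangent}
Let $\M_k$ be sets of simple geodesics converging uniformly to $\sigma=(0,\infty)$. Let $m_k\in\M_k$ and $\eps_k\to0$, and let $\T$ be the limit of $(\M_k-m_k)/\eps_k$. There is a second model in which, for every $(a,b)\in\T$, the geodesic $(a,\infty)$ is simple and does not cross $\sigma$ on the surface. The same holds with $b$ in place of $a$, in a third model. In particular, bounded subsets of $\T$ are thin.
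\end{lemma}
\begin{proof}
The map $(p,r)\mapsto(p,r)/(1+pr)$ is tangent to the identity at the origin. We may therefore compute $\T$ using the coordinates $(p,r)$. Write $m_k=(p_k,1/r_k)$, and change the model by $z\mapsto(z-p_k)/\eps_k$. Geodesics $\sigma_k\in\M_k$ giving the point $(a,b)$ now converge to $(a,\infty)$. Take the limit of these models modulo the deck group. Both $(a,\infty)$ and $\sigma$ are limits of translates of the simple geodesics $\sigma_k$, which proves the first claim. For $b$, first apply $z\mapsto1/\bar z$. The last claim follows from \cref{BS}.
\end{proof}

In the next two lemmas, $\T$ is a compact thin set of lines and $L$ is their union. Note that $L$ meets every vertical line in a nowhere dense set.

\begin{lemma}\label{mean}
Let $F$ be a continuous function on $[x_1,x_2]$ with graph in $L$. The slope of the chord of $F$ lies between the least and the greatest slopes of the lines of $\T$ meeting this graph.
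\end{lemma}
\begin{proof}
Choose $n_1,\dots,n_N$ among the lines meeting the graph, so that each such line is within $\eps$ of some $n_i$ on $[x_1,x_2]$. By thinness we can arrange that $N\eps\to0$ as $\eps\to0$. The closed sets $C_i=\{|F-n_i|\leq\eps\}$ cover the interval.

Put $t_0=x_1$. If $t_j<x_2$, some $C_i$ contains both $t_j$ and a larger point; put $t_{j+1}=\max C_i$. No index $i$ is used twice, so we reach $x_2$ in at most $N$ steps. At each step the increments of $F$ and of $n_i$ differ by at most $2\eps$. Add them up and let $\eps\to0$.
\end{proof}

Thus $F$ is Lipschitz. Where $F'(x)$ exists, it lies between the extreme slopes of the lines of $\T$ through $(x,F(x))$.

\begin{lemma}\label{paths}
\begin{enumerate}[(a)]
\item Suppose that uniformly bounded paths $I\to\mathbb R^2$, defined on a compact interval, have their limit set in $L$, and that their abscissas converge uniformly to a continuous injective function. Then they converge uniformly to a parametrisation of a graph in $L$.
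\item Suppose that $m\in\T$ meets no other line of $\T$ over a neighbourhood of $x$. Then a continuous graph in $L$ through $(x,m(x))$ coincides with $m$ near $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Otherwise some sub-paths, over parameter intervals shrinking to a point, would converge to a non-degenerate vertical segment in $L$.

(b) Suppose that no other line meets $m$ over $[x-2\delta,x+2\delta]$. For $n\in\T$, the slope of $n-m$ is then at most $|n-m|(t)/\delta$ in absolute value, for every $t\in[x-\delta,x+\delta]$. Let $F$ be the given function. By \cref{mean}, the supremum of $|F-m|$ within distance $\delta/2$ of $x$ is at most half of itself.
\end{proof}

\begin{lemma}\label{network}
Let $U_1,U_2\subset\mathbb R$ be perfect compact sets with $\min U_1>\max U_2$, and let $C,\kappa>0$. Let $P_u$, $u\in U_1$, and $Q_w$, $w\in U_2$, be lines. Suppose that $P_u$ and $Q_w$ are always distinct and meet at the abscissa $C(u-w)^\kappa$. Then $\kappa=1$, and one of the two coefficients of $Q_w$ is a non-constant affine function of $w$.
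\end{lemma}
\begin{proof}
Write $P_u=(a(u),b(u))$ and $Q_w=(a_*(w),b_*(w))$, so that
\begin{equation}\label{incidence}
a(u)-a_*(w)=C(u-w)^\kappa\,(b_*(w)-b(u)).
\end{equation}
Solving this for two fixed values of $w$ shows that $a$ and $b$ extend analytically to the convex hull of $U_1$. The same holds for $a_*$, $b_*$ and $U_2$. Since the sets are perfect, \eqref{incidence} holds on the product of the hulls. Applying $\partial_u\partial_w$ gives
\begin{equation}\label{ode}
(\kappa-1)(b_*(w)-b(u))=(u-w)(b'(u)+b_*'(w)).
\end{equation}
Applying it again gives $b''(u)=b_*''(w)$. Hence $b$ and $b_*$ are polynomials, and \eqref{ode} holds for all $u,w$.

If $\kappa\neq1$, putting $u=w$ gives $b=b_*$. Dividing by $u-w$ and letting $w\to u$ then gives $(\kappa+1)b'=0$. All the lines would be parallel, which is impossible. Thus $\kappa=1$, and \eqref{ode} shows that $b_*'=-b'$ is a constant. If it is non-zero we are done. Otherwise $b_*-b$ is a non-zero constant, and we conclude from \eqref{incidence}.
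\end{proof}

\section{Spiralling leaves}\label{s:spiral}
Fix a non-separating simple closed geodesic $c$ on $X$. Let $\alpha$ be a geodesic bounding a one-holed torus $T$ which contains $c$, and let $W$ be the other side of $\alpha$. Twisting $\alpha$ along a curve disjoint from $c$, we may assume by \cref{incomm} that $|\alpha|/|c|$ is irrational. Fix a lift $\tilde\alpha$.

The essential simple arcs of $W$ have lifts joining $\tilde\alpha$ to other lifts of $\alpha$. Let $A_W$ be the set of points of $\partial\widetilde X$, other than the endpoints of $\tilde\alpha$, at which these other lifts accumulate. Define $A_T$ in the same way. These are versions of McShane's Cantor set \cite{Mc}. They are invariant under Dehn twists along $\alpha$ and along curves in the respective subsurfaces.

\begin{lemma}\label{product}
We have $(\xi,\eta)\in\Sigma_0(X)$ for all $\xi\in A_W$ and $\eta\in A_T$. For uncountably many $\xi\in A_W$, the ray from $\tilde\alpha$ to $\xi$ crosses every simple closed geodesic in the interior of $W$ infinitely often. The same is true of $A_T$.
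\end{lemma}
\begin{proof}
An essential simple arc of $W$ and one of $T$ can be joined, end to prescribed end and with any amount of twisting, into a simple closed curve. Hence any two lifts of $\alpha$ used to define $A_W$ and $A_T$ are crossed by one lift of a simple closed geodesic. The first claim follows on passing to the limit.

Let $\nu$ be one of the uncountably many minimal measured laminations filling $W$. Approximate it projectively by simple closed geodesics, and take simple orthogeodesic arcs disjoint from these. Suitable lifts subconverge to a ray from $\tilde\alpha$ which does not cross $\nu$. This ray is asymptotic to a leaf of $\nu$, and its endpoint is as required.
\end{proof}

Choose such a point $\eta\in A_T$. Let $\tilde c$ and $\tilde c_1$ be the first two lifts of $c$ crossed by its ray. Choose endpoints $\alpha^+$ of $\tilde\alpha$ and $c^+$ of $\tilde c$ so that $\tilde\alpha$ and $\tilde c$ lie on the \emph{same side} of
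\[
\ell=(\alpha^+,c^+).
\]
Let $\alpha^-,c^-$ be the other endpoints. Let $\gamma_\alpha,\gamma_c$ be the generators of the stabilisers with attracting points $\alpha^+,c^+$. By \eqref{twist}, twisting $\eta$ along $c$ gives points
\[
\eta_m=\gamma_c^m\zeta_m\in A_T,\qquad\zeta_m\to\zeta,
\]
where $\zeta$ is an endpoint of $\tilde c_1$. By closedness, \cref{product} remains true with $\xi=\alpha^+$ or $\eta=c^+$. In particular $\ell\in\Sigma_0(X)$.

We use a model in which $\alpha^+=0$, $c^+=\infty$, and $\tilde\alpha,\tilde c$ lie on the right of $\ell$. By \cref{sign},
\begin{equation}\label{positive}
\text{every simple geodesic $(p,1/r)$ close to $\ell$ has $p\geq0$ and $r\geq0$.}
\end{equation}
So no such geodesic crosses $\ell$. The points of $\ell$ lying on no other simple geodesic thus form an open set. We call its components the \emph{gaps} of $\ell$.

Put $\lambda=e^{-|\alpha|}$ and $\mu=e^{-|c|}$. Then $1/\eta_m\sim C\mu^m$ for some $C>0$. In the coordinate $t=p/(1-p/\alpha^-)$ on the boundary, $\alpha^-$ is at infinity and $\gamma_\alpha$ is multiplication by $\lambda$. Let $A$ be the set of condensation points of $A_W$, regarded in this coordinate as a subset of $\mathbb R_{>0}$. It has no isolated point and has the same invariance as $A_W$. It contains all but countably many points of $A_W$.

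\begin{lemma}\label{gaps}
There is a closed null set $K\subset c$ such that every point of $c\setminus K$ has a neighbourhood in $c$ which is a limit of projections of segments lying in gaps of $\ell$.
\end{lemma}
\begin{proof}
For this proof take a model with $\tilde c=(0,\infty)$ and $\ell=(1,\infty)$. The translates $\ell_k=(\mu^k,\infty)$ converge to $\tilde c$. Let $\widetilde K$ be the closed set of points of $\tilde c$ which are subsequential limits of crossing points of $\ell_k$ with simple geodesics. It suffices to show that $\widetilde K$ is null.

Let $\sqrt{-1}\,v\in\widetilde K$. Along a subsequence there are simple geodesics $(p_k,q_k)$ with
\[
(\mu^k-p_k)(q_k-\mu^k)\to v^2,\qquad|p_k-\mu^k|\leq|q_k-\mu^k|.
\]
Choose $j=j(k)$ with $\mu<\mu^{-j}|p_k-\mu^k|\leq1$. The integers $j$ are bounded below.

The numbers $\mu^{k-j}$ are bounded. Otherwise the simple geodesics $\mu^{-k}(p_k,q_k)$, which cross $\ell$, would subconverge to $\ell$. We may therefore assume that
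\[
\mu^{k-j}\to p_0,\qquad\mu^{-j}p_k\to p,\qquad\mu^jq_k\to q,\qquad v^2=(p_0-p)q.
\]
The point $p_0$ is $0$ or a power of $\mu$, so $p_0\in E(X)$. The simple geodesics $\mu^{-j}(p_k,q_k)$ and $\mu^j(p_k,q_k)$ subconverge to non-degenerate geodesics, so $p,q\in E(X)$. Now apply \eqref{null}.
\end{proof}

The irrationality of $|\alpha|/|c|$ allows us to see one pattern of lines at every position along $\ell$.

\begin{lemma}\label{rescale}
There is $\theta>0$ with the following property. For every $s>0$ there is a sequence $\eps_k\to0$ such that, after dividing $y$ by $\eps_k$, the limit $\T$ of the set of simple geodesics near $\ell$ satisfies:
\begin{enumerate}[(i)]
\item every $(a,b)\in\T$ has $a\geq0$, $b\geq0$ and $b\notin(1,1+\theta]$;
\item for $u\in sA\cup\{0\}$ there are geodesics $p_{u,k},q_{u,k}\in\Sigma_0(X)$ converging, uniformly for bounded $u$, to the lines $y=u$ and $y=u+x$ respectively; for fixed $k$ the $p_{u,k}$ are pairwise disjoint, and so are the $q_{u,k}$;
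\item if points on simple geodesics converge to a point of a gap, and their rescaled ordinates are bounded, then their rescaled limit lies on a line of $\T$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $n_k,m_k\to\infty$ so that $\lambda^{n_k}/\eps_k\to s$, where $\eps_k=1/\eta_{m_k}$. If $\xi$ has coordinate $u/s$, put $p_{u,k}=(\gamma_\alpha^{n_k}\xi,c^+)$ and $q_{u,k}=(\gamma_\alpha^{n_k}\xi,\eta_{m_k})$. This gives (ii).

In (iii), the geodesics through the given points converge to $\ell$. By \eqref{positive} their rescaled coefficients are non-negative, and hence bounded.

It remains to exclude slopes near $1$. Take simple geodesics giving a point $(a,b)\in\T$ with $b>0$, and apply $\gamma_c^{-m_k}$. They converge to a simple geodesic $(c^-,\zeta(b))$. Here $\zeta(b)$ is a M\"obius function of $b$, independent of $s$, with $\zeta(1)=\zeta$. This geodesic spirals onto $c$, so it cannot cross $\tilde c_1$. By \cref{sign}, if $b$ is close enough to $1$ then $b=1$.
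\end{proof}

For $u>w$, the geodesics $p_{u,k}$ and $q_{w,k}$ cross at an abscissa tending to $u-w$. Since $s$ is arbitrary, since $\ell$ spirals onto $c$, and since non-separating closed geodesics are dense, we obtain the following.

\begin{corollary}\label{crossings}
Let $\sigma\in\Sigma_0(X)$ and $z\in\sigma$. There are two geodesics of $\Sigma_0(X)$, both arbitrarily close to $\sigma$, which cross arbitrarily close to $z$.
\end{corollary}

\section{Actions on gaps}\label{s:gaps}
In this section and the next, $h:U\to V$ is as in \cref{local}. We write $\mathcal S(Y)$ for $\Sigma(Y)$ if $Z=B$, and for $\Sigma_0(Y)$ if $Z=C$. In local arguments we lift $h$ to the universal covers without changing notation. We keep the notation of \S\ref{s:spiral}.

\begin{definition}
A simple geodesic $\ell'$ of $Y$ is \emph{$\alpha$-admissible} if there is an isometry $\Phi:\widetilde X\to\widetilde Y$ such that, for every $\xi\in A$, the geodesic $\Phi(\alpha^-,\xi)$ is simple and does not cross $\ell'$ on $Y$.
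\end{definition}

By compactness of the space of models, a limit of $\alpha$-admissible geodesics is $\alpha$-admissible. Our goal in this section is the following.

\begin{proposition}\label{core}
Let $J$ be an open segment which lies in a gap of $\ell$ and projects into $U$. Then $h$ maps $J$, preserving arc length, onto a segment of an $\alpha$-admissible geodesic.
\end{proposition}

We identify $J$ with an interval of the $x$-axis.

\begin{lemma}\label{straightgap}
The arc $h(J)$ is a segment of a geodesic $\ell'\in\mathcal S(Y)$, and no other geodesic of $\mathcal S(Y)$ meets it.
\end{lemma}
\begin{proof}
Let $x_0\in J$, and apply \cref{rescale} with any $s$. By thinness, there are $y_0>0$ and an interval $J_0$ around $x_0$ such that $J_0\times\{y_0\}$ is disjoint from all lines of $\T$. Hence $Z(X)$ misses $J_0\times\{\eps_ky_0\}$ for large $k$. Near $J$, the set $Z(X)$ lies in $\{y\geq0\}$. It follows that every arc of $Z(X)$ through $x_0$ is contained in $J$ near $x_0$.

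Apply this to the preimage of a short segment, centred at $h(x_0)$, of any geodesic of $\mathcal S(Y)$. We see that this geodesic coincides with $h(J)$ near $h(x_0)$.
\end{proof}

Choose a model for $Y$ in which $\ell'$ is the $x$-axis and $h(x,0)=(\varphi(x),0)$, with $\varphi$ increasing. We must show that $\varphi(x)/x$ is locally constant.

Fix $x_0\in J$ and $t_0\in A$, and put $s_0=x_0/t_0$. Choose compact intervals $I\subset\operatorname{int}I_1$ and $I_1\subset J$, with $x_0\in\operatorname{int}I$. Choose small perfect compact neighbourhoods $A_1$ of $t_0$ and $A_2$ of $0$ in $A\cup\{0\}$, and a small interval $\Lambda$ around $s_0$. We make these choices so that the following hold for $s\in\Lambda$, $u\in sA_1$ and $w\in sA_2$:
\begin{enumerate}[(a)]
\item $u-w\in\operatorname{int}I$;
\item over $I$, the lines $y=u$ and $y=w+x$ lie below $y=(1+\theta/2)x$;
\item a graph over a subinterval of $I_1$ with all slopes in $[0,1]$, which has a point below $y=(1+\theta/2)x$, stays strictly below $y=(1+\theta)x$.
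\end{enumerate}

Fix $s\in\Lambda$ for the next three lemmas. Let $G_k$ be the grid formed by the segments over $I$ of the $p_{u,k}$, $u\in sA_1$, and of the $q_{w,k}$, $w\in sA_2$. From now on $p_{u,k}$ and $q_{w,k}$ denote these segments. Let $\M_k$ be the set of geodesics of $\mathcal S(Y)$ meeting $h(G_k)$. By \cref{straightgap}, these sets converge uniformly to $\ell'$. They have positive diameter $\eps_k'$, since $G_k$ is not contained in an arc.

Choose $m_k^0\in\M_k$, and rescale on the side of $Y$ by
\[
(x,y)\mapsto\bigl(x,\,(y-m_k^0(x))/\eps_k'\bigr).
\]
The limit $\T'$ of $\M_k$ is a compact thin set of diameter $1$, by \cref{tangent}. We know no relation between $\eps_k$ and $\eps'_k$, and shall need none. By \cref{paths}(a), the arcs $h(p_{u,k})$ and $h(q_{w,k})$ converge to graphs $P_u$ and $Q_w$ over $\varphi(I)$, contained in the union of the lines of $\T'$. They satisfy
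\begin{equation}\label{meet}
P_u(\varphi(u-w))=Q_w(\varphi(u-w)).
\end{equation}

\begin{lemma}\label{shadow}
Let $m_k\in\M_k$. After rescaling, the preimages under $h$ of the segments of $m_k$ over $\varphi(I_1)$ converge to the graph of a function $\psi$ on $I_1$ with all slopes in $[0,1]$. We call $\psi$ the \emph{shadow} of the sequence $(m_k)$. If two sequences have distinct limit lines, which meet over $\varphi(x)$ with $x\in\operatorname{int}I_1$, then their shadows agree at $x$.
\end{lemma}
\begin{proof}
Before rescaling, the paths $x\mapsto h^{-1}(\varphi(x),m_k(\varphi(x)))$ converge uniformly to $x\mapsto(x,0)$. Each of them meets $G_k$. Consider the largest sub-path through such a meeting point which stays below $y=(1+\theta)x$ after rescaling. By \cref{rescale}(i), the lines of $\T$ meeting this region have slopes in $[0,1]$. By \cref{rescale}(iii) and \cref{mean,paths}, the sub-paths converge to a graph with slopes in $[0,1]$. By (b) and (c), this graph does not reach the top of the region. So the sub-path is the whole path for large $k$.

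For the last claim, the two geodesics meet for large $k$, at an abscissa tending to $\varphi(x)$. Hence their preimages meet at an abscissa tending to $x$.
\end{proof}

\begin{lemma}\label{ordered}
The graphs $P_u$ are pairwise disjoint and depend monotonically on $u$. The same holds for the $Q_w$.
\end{lemma}
\begin{proof}
Suppose that $P_u$ and $P_{u'}$ meet over $\varphi(x)$, with $u\neq u'$. Take geodesics of $\M_k$ through the images of the points of $p_{u,k}$ and $p_{u',k}$ over $x$. Their limits pass through the meeting point, while their shadows take the different values $u$ and $u'$ at $x$. By \cref{shadow}, the two limits are the same line $m$. Moreover, no other line of $\T'$ meets $m$ over a neighbourhood of $\varphi(x)$, since its shadow would agree somewhere near $x$ with both of these shadows. By \cref{paths}(b), $P_u=P_{u'}=m$ near $\varphi(x)$.

The set where $P_u$ and $P_{u'}$ agree is thus open and closed. So $P_u=m$ on all of $\varphi(I)$, and no other line meets $m$ over a neighbourhood of $\varphi(I)$. By \cref{paths}(b) again, any limit of images of grid segments which meets $m$ is equal to $m$. Every $q$-segment meets $p_{u,k}$, and every $p$-segment meets a $q$-segment. Hence $h(G_k)$ converges to $m$. Every line of $\T'$ then meets $m$ over $\varphi(I)$, so $\T'=\{m\}$. This contradicts $\operatorname{diam}\T'=1$.

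Now let $u_1<u_2<u_3$. The part of $h(q_{0,k})$ between $h(p_{u_1,k})$ and $h(p_{u_2,k})$ misses $h(p_{u_3,k})$. So $P_{u_3}$ cannot lie between $P_{u_1}$ and $P_{u_2}$. Likewise $P_{u_1}$ cannot lie between the other two. This proves monotonicity. The proof for the $Q_w$ is the same.
\end{proof}

\begin{lemma}\label{lines}
For all but countably many $u$ and $w$, the graphs $P_u$ and $Q_w$ are segments of lines of $\T'$.
\end{lemma}
\begin{proof}
Changing the sign of $y$ if necessary, suppose that $P_u$ increases with $u$. For $u_1<u_2$, no line of $\T'$ passes, as $x$ increases, from strictly above $P_{u_2}$ to strictly below $P_{u_1}$. Otherwise approximating geodesics would meet first $h(p_{u_2,k})$ and then $h(p_{u_1,k})$. Their shadow would pass from the value $u_2$ to the value $u_1$, whereas shadows are non-decreasing.

A subset of $\mathbb R$ has only countably many points isolated on one side. Apply this to the integrals of the $P_u$, which are ordered and uniformly Lipschitz. We find that, for all but countably many $u$, the graph $P=P_u$ is a uniform limit of other graphs of the family, both from above and from below. For such $u$, the preceding paragraph shows that every line of $\T'$ through a point of $P$ lies weakly above $P$ to the right of this point, and weakly below $P$ to its left.

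By the observation following \cref{mean}, the tangent line of $P$ has the same property wherever it exists. So the slope $\sigma(x_1,x_2)$ of the chord over $[x_1,x_2]$ is at most $P'(x_1)$, and at most $P'(x_2)$, whenever these exist. This says that $\partial_1\sigma\leq0\leq\partial_2\sigma$ almost everywhere. Thus $\sigma$ does not decrease when the interval is enlarged. But $\sigma(x_1,x_2)$ is a weighted mean of $\sigma(x_1,x)$ and $\sigma(x,x_2)$ for $x_1<x<x_2$. Hence $\sigma$ is constant and $P$ is affine.

All lines of $\T'$ through an interior point of $P$ have slope at least $P'$, and by \cref{mean} one of them has slope at most $P'$. Therefore $P\in\T'$.

For the $Q_w$, use instead that $\psi(x)-x$ is non-increasing for every shadow $\psi$.
\end{proof}

\begin{proof}[Proof of \cref{core}]
The non-exceptional parameters in \cref{lines} are dense in the perfect sets $sA_1$ and $sA_2$. For each exceptional parameter, redefine $P_u$ or $Q_w$ as a limit of lines attached to non-exceptional parameters converging to it. Now all $P_u$ and $Q_w$ belong to $\T'$, and \eqref{meet} still holds. Moreover $P_u\neq Q_w$. Indeed, choose non-exceptional $w',w''$ with $w'$ strictly between $w$ and $w''$. By \cref{ordered}, $Q_w$ does not meet $Q_{w''}$ over $\varphi(I)$, whereas $P_u$ does.

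Fix $t\in A_1\setminus\{t_0\}$. Write $P_{st_0}-Q_0=(a,b)$ and $P_{st}-Q_0=(a',b')$. By \eqref{meet}, these four numbers are non-zero and
\[
\frac{\varphi(st_0)}{\varphi(st)}=\frac{a/a'}{b/b'}.
\]
By \cref{tangent}, each of $a/a'$ and $b/b'$ is a cross-ratio of four points of $E(Y)$, one of which is $\infty$ in the relevant model. By \eqref{null}, the right-hand side lies in a null set independent of $s$. The left-hand side is continuous in $s\in\Lambda$, and is therefore constant.

Thus $\tau\mapsto\log\varphi(e^\tau)$ has constant increments of step $\log(t/t_0)$ on a fixed interval around $\log x_0$. This step can be made arbitrarily small, so the function is affine there. In other words, $\varphi(x)=Cx^\kappa$ near $x_0$, with $C,\kappa>0$.

Now take $s=s_0$, shrink $A_1$ and $A_2$, and apply \cref{network}. We get $\kappa=1$, so $h$ preserves arc length near $x_0$. We also find that one coefficient of $Q_w$ is a non-constant affine function of $w$. By \cref{tangent}, there is a model for $Y$ in which $(t,\infty)$ is simple and does not cross $\ell'$ for all small $t\in A$. Multiply this model by $\lambda^{-n}$ and pass to a limit modulo $\Gamma_Y$. Since $\lambda A=A$, the same property holds in the limit for all $t\in A$. Hence $\ell'$ is $\alpha$-admissible.
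\end{proof}

\section{Actions on closed geodesics}\label{s:closed}
So far, different gaps might be sent into unrelated geodesics. We now show that admissibility leaves only finitely many choices.

\begin{lemma}\label{multicurve}
Let $D$ be a pants decomposition of $X$ containing $c$ and $\alpha$, with pairwise incommensurable lengths. Write $D\setminus\{c\}=\{d_0=\alpha,d_1,\dots,d_{3g-5}\}$. If $\ell'$ is $\alpha$-admissible, there is a multicurve $M$ on $Y$ which does not cross $\ell'$ and consists of $3g-4$ distinct curves $d_j'\in\mathcal D(e^{-|d_j|})$. If $\ell'$ is a separating closed geodesic, then $M$ can be chosen in the closure of one side of it.
\end{lemma}
\begin{proof}
Let $\Phi$ be given by admissibility. Choose $\xi\in A$ whose ray crosses each of $d_1,\dots,d_{3g-5}$ infinitely often. Apply \eqref{twist} to the multicurve $D\setminus\{c\}$, with $e_0=\tilde\alpha$ and $\gamma_0=\gamma_\alpha$. All the points $\xi(N)$ belong to $A$. Let $\xi_n$ be the one with all exponents equal to $2n$, and put $\tau_n=\Phi(\alpha^-,\xi_n)$.

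Fix $j$, and let $e_i$ be the first lift of $d_j$ in the sequence $e_0,e_1,\dots$. For $m\in\mathbb Z$, let $\xi_{n,m}$ be the point with exponent $n+m$ along $d_j$ and $2n$ along the other curves. Put $\beta_n=\gamma_0^{2n}\cdots\gamma_{i-1}^{2n}\gamma_i^n$. As $n\to\infty$, \eqref{twist} gives
\[
\beta_n^{-1}\xi_n\to\gamma_i^+,\qquad\beta_n^{-1}\xi_{n,m}\to\gamma_i^m\gamma_{i+1}^+.
\]
Also $\beta_n^{-1}\alpha^-\to\gamma_i^-$. This is clear for $i=0$. For $i>0$, the point $\gamma_i^n\beta_n^{-1}\alpha^-$ stays in the closed arc cut off by $e_{i-1}$ on the side away from $e_i$.

Pass to a subsequence, the same for all $j$, along which $\Phi\beta_n$ converges modulo $\Gamma_Y$ to an isometry $\Phi_j$. The geodesics $\Phi_j(\gamma_i^-,\gamma_i^m\gamma_{i+1}^+)$ are simple. In a suitable model they are $(e^{-m|d_j|},\infty)$, and $\Phi_j(e_i)=(0,\infty)$. By \cref{progression}, the closure of the projection of $\Phi_j(e_i)$ contains some $d_j'\in\mathcal D(e^{-|d_j|})$.

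All the $\Phi_j(e_i)$ are limits of translates of the same simple geodesics $\tau_n$, which do not cross $\ell'$. So the $d_j'$ cross neither each other nor $\ell'$. They are distinct because their lengths are incommensurable. If $\ell'$ is closed and separating, we may assume that all the $\tau_n$ project into the closure of the same side.
\end{proof}

The set $U$ meets a non-separating closed geodesic, so by \cref{gaps,core} an admissible geodesic exists for a suitable choice of $c$. Decompositions $D$ as above exist by \cref{incomm}: replace the curves in $W$ one at a time, twisting each along a curve disjoint from all the others. Therefore $3g-4\leq3\,\mathrm{genus}(Y)-3$. By symmetry, \emph{$X$ and $Y$ have the same genus}.

\begin{lemma}\label{finite}
Let $c$ be a non-separating simple closed geodesic on $X$. There are a closed null set $K\subset c$ and finitely many non-separating simple closed geodesics on $Y$ with the following property. Every point of $(c\cap U)\setminus K$ has a neighbourhood in $c$ which $h$ maps isometrically into one of them.
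\end{lemma}
\begin{proof}
By \cref{incomm}, we can choose three curves $\alpha_i$ as in \S\ref{s:spiral}, and three pants decompositions $D_i\supset\{c,\alpha_i\}$, such that $c$ and the $3(3g-4)$ other curves have pairwise incommensurable lengths. Let $K$ be the union of the three sets given by \cref{gaps}.

Let $I$ be a short compact segment of $(c\cap U)\setminus K$. Passing to the limit in \cref{core}, we find that $h$ maps $I$ isometrically into a simple geodesic $c'$ which is $\alpha_i$-admissible for $i=1,2,3$. Let $M_1,M_2,M_3$ be the multicurves given by \cref{multicurve}. They range over a finite set, and no two of them have a common component. Each $M_i$ has one complementary piece $Y_i$ which is a one-holed torus or a four-holed sphere, and its other pieces are pairs of pants. The three pieces $Y_i$ are distinct, because their boundaries are.

Call a geodesic \emph{free} if it crosses no $M_i$. There is at most one free simple closed geodesic. Indeed, two crossing ones would fill each $Y_i$. Given two disjoint ones, each $M_i$ would contain one of them, and so two of the $M_i$ would share a component. There is also no free minimal lamination other than a closed geodesic, since it would fill each $Y_i$.

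Since $c'$ is free, there is a unique free simple closed geodesic $e$, and either $c'=e$ or both ends of $c'$ spiral onto $e$. In the second case, a regular neighbourhood of $c'\cup e$ is an essential pair of pants or one-holed torus. One of its boundary curves is not isotopic to $e$, and this curve is free, a contradiction. Thus $c'=e$, which is determined by $(M_1,M_2,M_3)$.

Finally, $c'$ is a component of at most one $M_i$. If $c'$ were separating, we could choose the $M_i$ as in the last sentence of \cref{multicurve}, and one of them would lie in the interior of one side of $c'$. Such a side contains at most $3g-5$ disjoint non-peripheral curves, a contradiction.
\end{proof}

\begin{proposition}\label{geodesics}
The map $h$ sends every segment in $U$ of a geodesic of $\Sigma_0(X)$ isometrically onto a segment of a geodesic of $\Sigma_0(Y)$. Segments of non-separating closed geodesics go to segments of non-separating closed geodesics. The same holds for $h^{-1}$.
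\end{proposition}
\begin{proof}
By density it suffices to treat a compact segment $I\subset U$ of a non-separating closed geodesic $c$. By \cref{finite} and continuity, $h(I)$ is an arc in a finite union of non-separating closed geodesics. It is therefore a geodesic polygonal arc with finitely many sides.

On the preimage of one side, $h$ is a monotone function with derivative $1$ almost everywhere. So it does not decrease the length of any subinterval. \Cref{finite} applies equally to $h^{-1}$ and the closed geodesic containing this side. Hence $h$ preserves arc length on $I$. By symmetry and density, $h$ and $h^{-1}$ do not increase the length of any segment of a geodesic of $\Sigma_0$ in their domains.

It remains to exclude corners. Suppose that $h(I)$ has a corner at $o=h(z)$, with sides on closed geodesics $c_1'$ and $c_2'$. The preimage of a short segment of $c_1'$ around $o$ is a polygonal arc which leaves $c$ at $z$. So a second non-separating simple closed geodesic $d$ passes through $z$.

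On each side of $c_i'$ there is a geodesic of $\Sigma_0(Y)$ spiralling onto it, obtained as a limit of twisted curves. Its strands pass by $o$ at distances comparable to the terms of a geometric sequence. So for arbitrarily small $\delta$ there is a quadrilateral $oPRQ$ with the following properties. Its sides are comparable to $\delta$. The sides $oP$ and $oQ$ lie on the two sides of the corner, and $PR$ and $RQ$ lie on geodesics of $\Sigma_0(Y)$. After dilation by $1/\delta$, these quadrilaterals converge to a non-degenerate Euclidean parallelogram.

The path $PRQ$ stays at a distance comparable to $\delta$ from $o$, and has length $|oP|+|oQ|+o(\delta)$. Its preimage is no longer, and joins two points of $c$ on opposite sides of $z$, at distance $|oP|+|oQ|$ from each other. This preimage therefore stays within $o(\delta)$ of $c$, and meets $d$ within $o(\delta)$ of $z$. Since $h$ preserves length along $d$, the path $PRQ$ passes within $o(\delta)$ of $o$. This is a contradiction.
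\end{proof}

\section{Local isometries}\label{s:iso}
We next show that an open set of simple geodesics determines the deck group. The following geodesics will be used to mark translation lengths.

\begin{lemma}\label{lasso}
Let $\gamma$ generate the stabiliser of a lift $\tilde d$ of a non-separating simple closed geodesic $d$. There is a point $\xi$, not fixed by $\gamma$, with $(\xi,\gamma\xi)\in\Sigma_0(X)$.
\end{lemma}
\begin{proof}
Take a one-holed torus containing $d$, with boundary $\alpha$. Its essential simple arc disjoint from $d$ has a lift joining some lift $\tilde\alpha$ to $\gamma\tilde\alpha$. Complete this arc to a simple closed curve by an essential arc outside the torus, and twist along $\alpha$ more and more. The corresponding lifts converge to $(\xi,\gamma\xi)$, where $\xi$ is an endpoint of $\tilde\alpha$.
\end{proof}

\begin{proposition}\label{descend}
Let $\Phi:\widetilde X\to\widetilde Y$ be an isometry, and $O$ an open set of geodesics meeting $\Sigma_0(X)$. Suppose that $\Phi$ maps $\Sigma_0(X)\cap O$ onto $\Sigma_0(Y)\cap\Phi(O)$, and that under this bijection the lifts of non-separating closed geodesics correspond. Then $\Phi$ descends to an isometry $X\to Y$.
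\end{proposition}
\begin{proof}
Identify $\widetilde X$ with $\widetilde Y$ by $\Phi$. The geodesics of $\Sigma_0(X)$ sharing an endpoint with another one form a countable union of closed sets. By \cref{regular} and the density of regular leaves, this union is meagre in $\Sigma_0(X)$. The same holds for $Y$. By Baire's theorem, some $\sigma\in\Sigma_0(X)\cap O$ shares no endpoint with any other geodesic of $\Sigma_0(X)\cup\Sigma_0(Y)$. In particular $\sigma$ covers a closed geodesic on neither surface.

Let $\tilde d_n\to\sigma$ be lifts of non-separating simple closed geodesics. Let $\gamma_n\in\Gamma_X$ and $\gamma_n'\in\Gamma_Y$ generate their stabilisers, with translation lengths $L_n$ and $L_n'$. Both lengths tend to infinity. Take $(\xi_n,\gamma_n\xi_n)$ as in \cref{lasso}. Translating by a power of $\gamma_n$, we arrange that the projection to $\tilde d_n$ of a fixed point of $\sigma$ lies between the projections of $\xi_n$ and $\gamma_n\xi_n$.

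These last two projections are $L_n$ apart. So every subsequence of the geodesics $(\xi_n,\gamma_n\xi_n)$ subconverges to a geodesic of $\Sigma_0(X)$ sharing an endpoint with $\sigma$, that is, to $\sigma$ itself. For large $n$ they lie in $O$, and hence are simple for $Y$. If $L_n'<L_n$, however, $(\xi_n,\gamma_n\xi_n)$ crosses its image under $\gamma_n'$. Thus $L_n'\geq L_n$, and equality follows by symmetry. We conclude that, in some neighbourhood $O_1\subset O$ of $\sigma$, every lift of a non-separating simple closed geodesic has the same stabiliser in $\Gamma_X$ and in $\Gamma_Y$.

Fix such a lift $\tilde d\in O_1$, with generator $\gamma$, and a base point on it. Let $\beta\in\Gamma_X$ be represented by a simple loop which meets $d$ only at the base point, and crosses it there. The elements $\gamma^n\beta\gamma^n$ are represented by Dehn twists of this loop, and their axes converge to $\tilde d$. So they belong to $\Gamma_Y$ for large $n$, and hence $\beta\in\Gamma_Y$.

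These elements $\beta$, together with $\gamma$, generate $\Gamma_X$. Indeed, fix one such loop $\beta_0$. The fundamental group of the complement of $d\cup\beta_0$ is generated by simple loops $\beta_1$ based at a corner adjacent to the terminal end of $\beta_0$. For each of them, one of $\beta_0\beta_1^{\pm1}$ is homotopic to a simple loop crossing $d$ once. Therefore $\Gamma_X\subset\Gamma_Y$, and by symmetry the two groups are equal.
\end{proof}

\section{Proof of the main theorems}
\begin{proof}[Proof of \cref{local}]
Let $\Delta$ be a small open disc around a point of $U\cap C(X)$. We take it so small that $\overline\Delta\cap Z(X)$ lies in $U$ and is mapped into an embedded disc of $Y$. Lift both discs, and call \emph{chord} a non-empty intersection of $\Delta$ with a geodesic of $\Sigma_0(X)$. By \cref{geodesics}, $h$ maps each chord isometrically onto a geodesic segment. We claim that on each chord $\sigma$, the map $h$ agrees with an isometry $X\to Y$.

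Suppose first that $\sigma$ is crossed by another chord $\tau$. Apply \cref{crossings} at a point of $\tau\setminus\sigma$. We obtain chords $p$ and $q$ which form a non-degenerate triangle with $\sigma$ inside $\Delta$. The image triangle has the same side lengths. So an isometry $\Phi:\widetilde X\to\widetilde Y$ agrees with $h$ on $\sigma\cup p\cup q$.

Every chord close to $\sigma$ meets $p$ and $q$ at two distinct points, so $h=\Phi$ on it as well. Conversely, a geodesic of $\Sigma_0(Y)$ close to $\Phi(\sigma)$ has a segment in $V$ joining $\Phi(p)$ to $\Phi(q)$, and $h^{-1}=\Phi^{-1}$ on this segment. By \cref{geodesics}, the hypotheses of \cref{descend} hold on a neighbourhood of the geodesic containing $\sigma$. Hence $\Phi$ descends to an isometry $X\to Y$.

By \cref{crossings}, every chord is a limit of chords of this kind. There are only finitely many isometries $X\to Y$, so the claim holds for all chords.

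Every point $x\in U\cap C(X)$ lies on a chord of such a disc, so $h(x)=f(x)$ for some isometry $f$. If no non-trivial isometry of $X$ fixes $x$, then distinct isometries $X\to Y$ take distinct values at $x$. By finiteness and continuity, the same $f$ serves for all points of $C(X)$ near $x$.
\end{proof}

\begin{proof}[Proof of \cref{main}]
Apply the claim in the preceding proof with $U=Z(X)$ and $V=Z(Y)$. The set $\mathrm{Fix}$ of points fixed by some non-trivial isometry of $X$ is a finite union of points and simple closed geodesics. Two isometries $X\to Y$ which agree at a point outside $\mathrm{Fix}$ are equal.

A simple closed geodesic $c$ not contained in $\mathrm{Fix}$ meets it in a finite set. Covering $c$ by overlapping chords, we see that $h$ agrees on all of $c$ with a single isometry $f_c$. Given two such geodesics $c$ and $d$, choose a third one, $e$, which meets $c$ in more than $\#(c\cap\mathrm{Fix})$ points and $d$ in more than $\#(d\cap\mathrm{Fix})$ points. Then $f_c=f_e=f_d$.

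The union of these geodesics is dense in $C(X)$, so $h$ agrees with one isometry on $C(X)$. This isometry is unique because $C(X)\not\subset\mathrm{Fix}$.
\end{proof}

We close with some questions left open here. One may ask whether the same rigidity holds for surfaces with cusps or boundary, and for the union of the geodesics with a bounded number of self-intersections. It would also be interesting to know what the homeomorphism type of the Birman--Series set remembers of a metric of variable negative curvature.

\end{document}
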